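\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\relbd}{relbd}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\skel}{skel}

\begin{document}

\title{Flag measures on skeleta and Klee's problem\\ on isoperimetric ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For a convex polytope $P\subset\R^d$, let $\zeta_k(P)$ be the total volume of its $k$-faces. Eggleston, Gr\"unbaum and Klee (1964) showed that, for $r<s$, the ratio $\zeta_s(P)^{1/s}/\zeta_r(P)^{1/r}$ is bounded if $s\ge d-1$ or if $r$ divides $s$, and Klee (1970) asked about the remaining cases. We prove that the ratio is always bounded, independently of $d$. In fact, $(k!\,\zeta_k)^{1/k}$ decreases with $k$, for the skeleta of every convex body. The estimate for consecutive skeleta is optimal up to an absolute factor, and it has an analogue for the Holmes--Thompson areas of any normed space. For the proof, the volumes of the faces are distributed over flags, as in the flag representation of projection functions, with weights supplied by the polynomial method.
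\end{abstract}

\section{Introduction}

Let $\cK$ be the set of non-empty compact convex sets (convex bodies) in $\R^d$, $d\ge2$, and let $\cP\subset\cK$ be the set of polytopes. For $K\in\cK$ and $k\in\{1,\dots,d\}$, the $k$-skeleton $\skel_kK$ is the union of all faces of $K$ of dimension at most $k$, where $K$ counts as a face of itself. We put
$$
\zeta_k(K):=\cH^k(\skel_kK)\in[0,\infty],
$$
where $\cH^k$ is the $k$-dimensional Hausdorff measure. For a polytope $P$, with set $\cF_k(P)$ of $k$-faces, this is
$$
\zeta_k(P)=\sum_{F\in\cF_k(P)}V_k(F).
$$
Thus $\zeta_1$ is the total edge length and, for $d$-polytopes, $\zeta_{d-1}$ is the surface area and $\zeta_d$ is the volume.

The isoperimetric inequality bounds $\zeta_d^{1/d}$ by a multiple of $\zeta_{d-1}^{1/(d-1)}$. More generally, one may consider the {\it isoperimetric ratios}
\begin{equation}\label{ratio}
\zeta_s(P)^{1/s}\big/\zeta_r(P)^{1/r},\qquad r,s\in\{1,\dots,d\},\ r\ne s,
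\end{equation}
of $d$-polytopes $P$. For $s<r$ they are unbounded, as the boxes $[0,1]^s\times[0,\ee]^{d-s}$ show. For $r<s$, Eggleston, Gr\"unbaum and Klee \cite{EGK} proved boundedness if $s=d$, if $s=d-1$, or if $r$ divides $s$. Klee \cite{Klee} posed the problem of deciding the other cases, the first of which is $(d,r,s)=(5,2,3)$. We are not aware of an earlier solution. Our main result answers the question for all triples and for all convex bodies.

\begin{theorem}\label{TH1}
For $2\le k\le d$ and $K\in\cK$, we have
\begin{equation}\label{th1}
\big(k!\,\zeta_k(K)\big)^{k-1}\le\pi^{-k/2}\,\big((k-1)!\,\zeta_{k-1}(K)\big)^k .
\end{equation}
Consequently, for $1\le r<s\le d$,
\begin{equation}\label{th1b}
\big(s!\,\zeta_s(K)\big)^{1/s}\le\Big(\frac rs\Big)^{\frac12\log\pi}\big(r!\,\zeta_r(K)\big)^{1/r}.
\end{equation}
\end{theorem}

Hence the ratio \eqref{ratio} is bounded precisely if $r<s$, and then it is less than one. We shall see that the factor $\pi^{-k/2}$ in \eqref{th1} cannot be replaced by a number smaller than $e^{-k}/(3k)$, if the inequality is to hold in all dimensions. After taking $k$th roots, \eqref{th1} is therefore sharp up to an absolute constant.

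The obvious approach to \eqref{th1} is to add the isoperimetric inequalities of all $k$-faces. It fails because, for $k\le d-2$, a $(k-1)$-face may lie in arbitrarily many $k$-faces, whereas $\zeta_{k-1}$ counts it only once. We overcome this by passing from faces to flags, which are also used by Goodey, Hinderer, Hug, Rataj and Weil \cite{GHHRW}. Extending work of Ambartzumian, they represent the projection functions
$$
v_j(K,E):=V_j(K|E),\qquad E\in G(d,j),
$$
as integrals over the flag manifold $F(d,d-j)$. This manifold consists of the pairs $(u,U)$, where $U$ belongs to the Grassmannian $G(d,d-j)$ and $u\in U$ is a unit vector. For a polytope and $j=k-1$, their measure is
\begin{equation}\label{tau}
\tau_{k-1}(P,\cdot)=\sum_{F\in\cF_{k-1}(P)}V_{k-1}(F)\int_{n(P,F)}{\bf 1}\{(u,F^\perp)\in\cdot\}\,\cH^{d-k}(du),
\end{equation}
where $n(P,F)$ is the set of outer unit normals of $P$ at $F$. So the volume of $F$ is spread over the fibre above $F^\perp$. Our construction is similar, with a different measure on the fibre. If $u(F,G)$ is the outer unit normal of $F$ within a $k$-face $G\supset F$, our measures have the form
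\begin{equation}\label{sigma}
\sigma=\sum_FV_{k-1}(F)\sum_{G\supset F}\beta(F,G)\,{\bf 1}\{(u(F,G),F^\perp)\in\cdot\},
\end{equation}
with $\beta\ge0$ and $\sum_G\beta(F,G)=1$. Their total mass is at most $\zeta_{k-1}(P)$. On the other hand, Minkowski's inequality bounds from below the mass on the flags of a single face $G$, in terms of a Wulff shape determined by the numbers $\beta(F,G)$.

To make these Wulff shapes large, we count polynomials. Here we use the method of handicaps, which Yu and Zhao \cite{YZ} introduced for the joints problem of incidence geometry. The weights $\beta$ are also related to the factorizations of Carbery and Tang \cite{CT}. The link with Wulff shapes comes from an estimate for the dimension of certain spaces of polynomials (Lemma \ref{local}).

The argument allows each face to carry its own Euclidean structure. This leads to a second result, in which the faces are measured by the projection functions of an arbitrary body $M$. Writing $L(F)$ for the linear subspace parallel to $\aff F$, we put
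$$
\zeta_k(P,M):=\sum_{F\in\cF_k(P)}V_k(F)\,v_k(M,L(F)).
$$
If $M$ is the dual unit ball of a norm, this is the Holmes--Thompson area of $\skel_kP$, multiplied by the volume of the $k$-dimensional Euclidean unit ball.

\begin{theorem}\label{TH2}
For $2\le k\le d$, $P\in\cP$ and every $M\in\cK$ with interior points, we have
\begin{equation}\label{th2}
\big(k!\,\zeta_k(P,M)\big)^{k-1}\le\pi^{-k/2}\,\big((k-1)!\,\zeta_{k-1}(P,M)\big)^k .
\end{equation}
\end{theorem}

Section 2 contains notation and two lemmas on general position. The flag measure is constructed in Section 3, and Theorems \ref{TH1} and \ref{TH2} are derived in Sections 4 and 5. Section 6 gives the example which shows that the constant has the right order, and Section 7 collects some further remarks. The dimension estimate is proved in the Appendix.

\section{Preliminaries}

For the standard notions of convex geometry we refer to \cite{S}. The support function of $W$ is $h(W,\cdot)$, and $x_+:=\max\{x,0\}$. A polytope of dimension $k$ is called a $k$-polytope, and $F\prec G$ means that $F$ is a facet of $G$. We then call $(F,G)$ a {\it flag}. If $G$ is a $k$-polytope and $W$ is a convex body in a $k$-dimensional Euclidean space, Minkowski's inequality (see \cite[Section 7.2]{S}) states that
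\begin{equation}\label{mink}
\sum_{F\prec G}V_{k-1}(F)\,h(W,u(F,G))\ge k\,V_k(G)^{\frac{k-1}k}\,V_k(W)^{\frac1k}.
\end{equation}

Polynomials have complex coefficients. The {\it degree in direction $u$} of a polynomial $f$ is the largest degree of the polynomials $t\mapsto f(z+tu)$. It is less than an integer $b\ge1$ if and only if $\partial_u^bf=0$. Hence a bound for this degree passes from $f$ to its homogeneous parts.

Let $2\le k\le d$. For a finite family $\cG$ of $k$-polytopes in $\R^d$, let $\cF(\cG)$ be the set of all facets of its members. A polytope which is a facet of several members occurs in $\cF(\cG)$ only once. By a {\it weighted family} we mean a finite non-empty family $\cG$ of $k$-polytopes with the following properties and data.
\begin{enumerate}
\item[(i)] The subspaces $L(G)$, $G\in\cG$, are pairwise distinct.
\item[(ii)] Each $L(G)$ carries a scalar product $\langle\cdot,\cdot\rangle_G$. The corresponding volumes are denoted by $V_j^G$, and the normals $u(F,G)\in L(G)$ refer to this scalar product.
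\item[(iii)] Each $F\in\cF(\cG)$ has a weight $A(F)$, and $A(F)\ge V^G_{k-1}(F)$ whenever $F\prec G$.
\end{enumerate}
We put $V(G):=V_k^G(G)$ and, for subfamilies $\cG'\subset\cG$,
$$
V(\cG'):=\sum_{G\in\cG'}V(G),\qquad A(\cG'):=\sum_{F\in\cF(\cG')}A(F).
$$
For Theorem \ref{TH1}, all scalar products will be induced from $\R^d$, and $A(F)=V_{k-1}(F)$.

The first lemma represents flags as incidences of points and lines.

\begin{lem}\label{dual}
For a weighted family $\cG$, there are pairwise distinct points $p_G\in\R^k$, linear isomorphisms $\Lambda_G:\R^k\to L(G)$, $G\in\cG$, and lines $\ell_F\subset\R^k$, $F\in\cF(\cG)$, such that
$$
\ell_F=\{p_G+t\,\Lambda_G^{-1}u(F,G):t\in\R\}\qquad\text{whenever }F\prec G .
$$
\end{lem}

\begin{proof}
Generic linear forms $\xi_1,\dots,\xi_k$ on $\R^d$ are linearly independent on each $L(G)$, and we fix such forms. For $G\ne G'$, the space $L(G)+L(G')$ has dimension greater than $k$. Hence the linear forms which agree on it with a linear combination of $\xi_1,\dots,\xi_k$ make up a proper subspace of the dual of $\R^d$. We choose $\xi_0$ outside these finitely many subspaces.

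Let $p_G$ be the unique $x\in\R^k$ with $\xi_0=\sum_ix_i\xi_i$ on $L(G)$. By the choice of $\xi_0$, these points are distinct. Define $\Lambda_G$ by
$$
\langle\Lambda_Gy,z\rangle_G=\sum_{i=1}^ky_i\,\xi_i(z),\qquad y\in\R^k,\ z\in L(G),
$$
and let $\ell_F$ be the set of all $x\in\R^k$ with $\xi_0=\sum_ix_i\xi_i$ on $L(F)$. If $F\prec G$, then $x\in\ell_F$ holds if and only if $\Lambda_G(x-p_G)$ is orthogonal to $L(F)$, that is, a multiple of $u(F,G)$.
\end{proof}

Condition (i) can be achieved by a small projective perturbation. For $c\in\R^d$, let $\Phi_c(x):=x/(1-\langle c,x\rangle)$. For a given polytope and small $c$, this map preserves convexity and the facial structure. As $c\to0$, the image of each face $F$ converges to $F$, and $L(\Phi_cF)\to L(F)$.

\begin{lem}\label{perturb}
Let $\cG$ be a finite family of $k$-polytopes with pairwise distinct affine hulls. Then there are arbitrarily small $c\in\R^d$ for which the subspaces $L(\Phi_cG)$, $G\in\cG$, are pairwise distinct.
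\end{lem}

\begin{proof}
Put $\widehat G:=\lin(G\times\{1\})\subset\R^{d+1}$ and $H_c:=\{(x,\langle c,x\rangle):x\in\R^d\}$. Since $\Phi_c$ is induced by the linear map $(x,t)\mapsto(x,t-\langle c,x\rangle)$, we have
$$
L(\Phi_cG)=\{x:(x,\langle c,x\rangle)\in\widehat G\}.
$$
Suppose that $L(\Phi_cG)=L(\Phi_cG')$, where $G\ne G'$. Then the $k$-dimensional space $\widehat G\cap H_c$ is contained in $\widehat G\cap\widehat G'$, which has dimension at most $k$. So $\widehat G\cap\widehat G'$ is non-zero and lies in $H_c$. For each pair $G,G'$, this confines $c$ to a hyperplane.
\end{proof}

\section{Construction of the flag measure}

Throughout this section, $\cG$ is a weighted family. We call real numbers $a_G$, $G\in\cG$, and $t_F$, $F\in\cF(\cG)$, {\it admissible} if the numbers
$$
\beta(F,G):=(a_G-t_F)_+,\qquad F\prec G,
$$
satisfy
\begin{equation}\label{adm}
\sum_{G\in\cG:\,F\prec G}\beta(F,G)=1\qquad\text{for all }F\in\cF(\cG).
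\end{equation}
We then give the flag $(F,G)$ the mass $A(F)\beta(F,G)$. In the Euclidean case this is the measure \eqref{sigma}. The mass on the flags of $G$ is
$$
\sigma_G:=\sum_{F\prec G}A(F)\,\beta(F,G),
$$
and the Wulff shape associated with $G$ is
$$
W_G:=\{z\in L(G):|\langle z,u(F,G)\rangle_G|\le\beta(F,G)\text{ for all }F\prec G\}.
$$

The first proposition shows that these bodies cannot all be small, however many members share a facet.

\begin{prop}\label{PRP1}
For every choice of admissible numbers,
\begin{equation}\label{prp1}
\sum_{G\in\cG}V_k^G(W_G)\ge\frac{\pi^{k/2}}{k!}.
\end{equation}
\end{prop}

\begin{proof}
We use the points, lines and maps of Lemma \ref{dual}. Fix $n\in\N$ and put $\alpha_G:=\lceil na_G\rceil$. These integers are the handicaps of \cite{YZ}, and the vanishing argument below is adapted from that paper.

Let $\Pi_n$ be the space of polynomials on $\R^k$ of degree at most $n$. For $f\in\Pi_n$, define a polynomial on $L(G)$ by $f_G(z):=f(p_G+\Lambda_G^{-1}z)$. Let $f_{G,j}$ be its homogeneous part of degree $j$, with $f_{G,j}:=0$ for $j<0$. For $m\in\mathbb Z$, let $U_m$ be the space of all $f\in\Pi_n$ which vanish at each $p_G$ to order at least $m+\alpha_G$. These spaces decrease from $\Pi_n$ to $\{0\}$ as $m$ increases. Finally, let $D_G(n)$ be the space of polynomials on $L(G)$ which, for every $F\prec G$, have degree at most $n\beta(F,G)+1$ in direction $u(F,G)$.

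We claim that
\begin{equation}\label{claim}
f_{G,m+\alpha_G}\in D_G(n)\qquad\text{for }f\in U_m,\ G\in\cG .
\end{equation}
Let $F\prec G$, and choose orthonormal coordinates $z=(z_1,z')$ in $L(G)$ with first basis vector $u(F,G)$. Suppose that the monomial $z_1^j(z')^\omega$ occurs in $f_{G,m+\alpha_G}$, so that $j+|\omega|=m+\alpha_G$. Let $g\in\Pi_n$ be the polynomial with $g_G=\partial_{z'}^\omega f_G$. It arises from $f$ by $|\omega|$ directional derivatives. Its restriction to $\ell_F$ is not identically zero, because the coefficient of $z_1^j$ in $g_G(z_1,0)$ does not vanish.

If $F\prec G'$, then $p_{G'}\in\ell_F$, and $g$ vanishes there to order at least
$$
m+\alpha_{G'}-|\omega|=j+\alpha_{G'}-\alpha_G .
$$
The points $p_{G'}$ are distinct, so counting the zeros of $g$ on $\ell_F$ gives
$$
\sum_{G':\,F\prec G'}(j+\alpha_{G'}-\alpha_G)_+\le n .
$$
Since $\alpha_{G'}-\alpha_G\ge n(a_{G'}-a_G)-1$, it follows that
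$$
\sum_{G':\,F\prec G'}(a_{G'}-t)_+\le1\qquad\text{for }t:=a_G-\frac{j-1}n .
$$
As a function of $t$, this sum is strictly decreasing as long as it is positive, and by \eqref{adm} it equals $1$ at $t_F$. Hence $t\ge t_F$, and so $j\le n(a_G-t_F)+1\le n\beta(F,G)+1$. This proves \eqref{claim}.

The linear map $f\mapsto(f_{G,m+\alpha_G})_{G\in\cG}$ on $U_m$ has kernel $U_{m+1}$. By \eqref{claim}, the dimension of $U_m/U_{m+1}$ is therefore at most the sum, over $G$, of the dimensions of the homogeneous components of degree $m+\alpha_G$ of $D_G(n)$. Summation over $m$ yields
$$
\frac{n^k}{k!}\le\dim\Pi_n\le\sum_{G\in\cG}\dim D_G(n).
$$
The normals $u(F,G)$, $F\prec G$, span $L(G)$. Thus Lemma \ref{local} in the Appendix shows that
$$
\limsup_{n\to\infty}n^{-k}\dim D_G(n)\le\pi^{-k/2}\,V_k^G(W_G),
$$
and \eqref{prp1} follows.
\end{proof}

Next, we adjust the admissible numbers so that $\sigma_G$ becomes proportional to $V(G)$. For this we may have to pass to a subfamily, which is again a weighted family.

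\begin{prop}\label{PRP2}
There are a non-empty subfamily $\cG_0\subset\cG$, a positive number $\lambda\le A(\cG)/V(\cG)$ and admissible numbers for $\cG_0$ such that
$$
\sigma_G=\lambda V(G)\qquad\text{for all }G\in\cG_0 .
$$
\end{prop}

\begin{proof}
Let $\lambda$ be the minimum of $A(\cG')/V(\cG')$ over all non-empty subfamilies $\cG'$. Among the minimizers, let $\cG_0$ be minimal with respect to inclusion. Then $A(\cG_0)=\lambda V(\cG_0)$, and there is a $\delta>0$ such that
\begin{equation}\label{gap}
A(\cG')-\lambda V(\cG')\ge\delta\qquad\text{for }\emptyset\ne\cG'\subsetneq\cG_0 .
\end{equation}
In the rest of the proof, $G$ runs through $\cG_0$ and $F$ through $\cF(\cG_0)$. We consider the continuously differentiable function
$$
\Psi(a,t):=\sum_FA(F)\Big(t_F+\frac12\sum_{G:\,F\prec G}(a_G-t_F)_+^2\Big)-\lambda\sum_GV(G)\,a_G .
$$
The equations $\partial\Psi/\partial t_F=0$ are the conditions \eqref{adm}, and the equations $\partial\Psi/\partial a_G=0$ say that $\sigma_G=\lambda V(G)$. So it suffices to show that $\Psi$ attains a minimum.

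Adding the same constant to all variables does not change $\Psi$. We may thus restrict ourselves to the closed set where $\min_Ga_G=0$. Put
$$
\bar a:=\max_Ga_G,\qquad m_F:=\max_{G:\,F\prec G}a_G,\qquad\psi(x):=\tfrac12x_+^2-x .
$$
For $0\le y<\bar a$, the subfamily $\cG_y':=\{G:a_G>y\}$ is non-empty and proper. Hence \eqref{gap} gives
$$
\sum_FA(F)\,m_F-\lambda\sum_GV(G)\,a_G=\int_0^{\bar a}\big(A(\cG'_y)-\lambda V(\cG'_y)\big)\,dy\ge\delta\bar a .
$$
Keeping only the largest term of each inner sum in $\Psi$, we obtain
$$
\Psi(a,t)\ge\delta\bar a+\sum_FA(F)\,\psi(m_F-t_F).
$$
The function $\psi$ is bounded from below and tends to infinity as $|x|\to\infty$. Therefore the sublevel sets of the restricted function are compact, and the minimum exists.
\end{proof}

Together, the two propositions give an isoperimetric inequality in which each shared facet is counted once.

\begin{prop}\label{PRP3}
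Every weighted family $\cG$ satisfies
\begin{equation}\label{prp3}
\big(k!\,V(\cG)\big)^{k-1}\le\pi^{-k/2}\,\big((k-1)!\,A(\cG)\big)^k .
\end{equation}
\end{prop}

\begin{proof}
Choose $\cG_0$, $\lambda$ and admissible numbers as in Proposition \ref{PRP2}, and let $G\in\cG_0$. The support function of $W_G$ at $u(F,G)$ is at most $\beta(F,G)$. By (iii) and \eqref{mink}, applied in the Euclidean space $L(G)$, we get
$$
\lambda V(G)=\sigma_G\ge k\,V(G)^{\frac{k-1}k}\,V_k^G(W_G)^{\frac1k},
$$
that is, $V_k^G(W_G)\le(\lambda/k)^k\,V(G)$. Proposition \ref{PRP1} for $\cG_0$ now shows that
$$
\frac{\pi^{k/2}}{k!}\le\Big(\frac\lambda k\Big)^kV(\cG_0)\le\Big(\frac{A(\cG)}{k\,V(\cG)}\Big)^kV(\cG),
$$
which is equivalent to \eqref{prp3}.
\end{proof}

\section{Proof of Theorem \ref{TH1}}

Let $\cG$ be a finite family of $k$-polytopes with pairwise distinct affine hulls. We apply Proposition \ref{PRP3}, with the scalar product of $\R^d$, to the perturbed families of Lemma \ref{perturb}. Letting $c\to0$, we obtain
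\begin{equation}\label{family}
\Big(k!\sum_{G\in\cG}V_k(G)\Big)^{k-1}\le\pi^{-k/2}\Big((k-1)!\sum_{F\in\cF(\cG)}V_{k-1}(F)\Big)^k .
\end{equation}
Every face $G$ of a convex body $K$ satisfies $G=K\cap\aff G$, so distinct faces have distinct affine hulls. Thus \eqref{family} already contains \eqref{th1} for polytopes.

Now let $K\in\cK$, where we may assume that $\zeta_{k-1}(K)<\infty$. Let $\cG$ be a finite family of $k$-faces of $K$. We call a $(k-1)$-face $F$ of $K$ {\it shared} if it lies in $m_F\ge2$ members of $\cG$. Two members of $\cG$ intersect in a face of smaller dimension or not at all. Their intersection is therefore a shared face or has $\cH^{k-1}$-measure zero. In particular, there are only finitely many shared faces, and
\begin{equation}\label{overlap}
\begin{aligned}
&\sum_{G\in\cG}\cH^{k-1}(\relbd G)-\sum_{F\text{ shared}}(m_F-1)V_{k-1}(F)\\
&\qquad=\cH^{k-1}\Big(\bigcup_{G\in\cG}\relbd G\Big)\le\zeta_{k-1}(K).
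\end{aligned}
\end{equation}

For each shared face $F$, choose $(k-1)$-polytopes $F^j\subset\relint F$ which converge to $F$ as $j\to\infty$. For $G\in\cG$, choose $k$-polytopes $Q_G^j\subset\relint G$ converging to $G$. Let $G^j$ be the convex hull of $Q_G^j$ and of all $F^j$ with $F\subset G$. Then $G^j\to G$ and $\aff G^j=\aff G$.

If $F\subset G$ is shared, then $\aff F$ supports $G$ within $\aff G$. It meets neither $Q_G^j$ nor the relative interior of another shared face in $G$. Hence $F^j$ is a facet of $G^j$. For the family $\{G^j:G\in\cG\}$, the sum on the right-hand side of \eqref{family} is thus at most
$$
\sum_{G\in\cG}\cH^{k-1}(\relbd G^j)-\sum_{F\text{ shared}}(m_F-1)V_{k-1}(F^j).
$$
Volume and surface area are continuous, so \eqref{family} and \eqref{overlap} give, in the limit,
$$
\Big(k!\sum_{G\in\cG}V_k(G)\Big)^{k-1}\le\pi^{-k/2}\big((k-1)!\,\zeta_{k-1}(K)\big)^k .
$$

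The bound does not depend on $\cG$. Hence $K$ has at most countably many $k$-faces, and the same bound holds for the sum over all of them. The remaining part of $\skel_kK$ lies in $\skel_{k-1}K$, which has finite $\cH^{k-1}$-measure and so has $\cH^k$-measure zero. This proves \eqref{th1}.

With $y_k:=(k!\,\zeta_k(K))^{1/k}$, inequality \eqref{th1} reads $y_k\le\pi^{-1/(2(k-1))}y_{k-1}$. Since $\sum_{j=r}^{s-1}1/j\ge\log(s/r)$, iteration yields \eqref{th1b}.\qed

\section{Proof of Theorem \ref{TH2}}

To choose the scalar products in (ii), we use the following theorem of Ball \cite{Ball}: {\it every $k$-dimensional convex body in a $k$-dimensional Euclidean space has a linear image of volume one, all of whose orthogonal projections onto hyperplanes have $(k-1)$-dimensional volume at least one.}

We may assume that $\dim P\ge k$. The projection functions of $M$ are continuous, hence $\zeta_j(\Phi_cP,M)\to\zeta_j(P,M)$ as $c\to0$. By Lemma \ref{perturb}, we may therefore also assume that $\cG:=\cF_k(P)$ satisfies (i). We put
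$$
A(F):=V_{k-1}(F)\,v_{k-1}(M,L(F)),\qquad F\in\cF(\cG)=\cF_{k-1}(P).
$$

Fix $G\in\cG$, translate it into $L:=L(G)$, and let $M_G:=M|L$. Then $v_j(M,E)=v_j(M_G,E)$ for all $j$-dimensional subspaces $E\subset L$. Let $T$ be a linear automorphism of $L$ such that $TM_G$ has the properties in Ball's theorem, and let $R$ be the inverse of its adjoint. For every $j$-dimensional convex body $C\subset L$, we have
\begin{equation}\label{inv}
V_j(C)\,v_j(M_G,L(C))=V_j(RC)\,v_j(TM_G,L(RC)).
\end{equation}
Indeed, it suffices to check this for a parallelepiped $C$ spanned by vectors $x_1,\dots,x_j$. The left-hand side is then the volume of the image of $M_G$ under the map $y\mapsto(\langle y,x_i\rangle)_{i=1}^j$, and $\langle Ty,Rx_i\rangle=\langle y,x_i\rangle$.

Define $\langle x,y\rangle_G:=\langle Rx,Ry\rangle$. From \eqref{inv} with $j=k$ and with $j=k-1$, we get
$$
V(G)=V_k(RG)=V_k(G)\,v_k(M,L(G))
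$$
and
$$
V_{k-1}^G(F)=V_{k-1}(RF)\le A(F),\qquad F\prec G .
$$
So $\cG$ is a weighted family with $V(\cG)=\zeta_k(P,M)$ and $A(\cG)=\zeta_{k-1}(P,M)$. Now \eqref{th2} follows from Proposition \ref{PRP3}.\qed

\section{A concrete example}

Let $C_k$ be the smallest number which can replace $\pi^{-k/2}$ in \eqref{th1}, simultaneously for all dimensions $d\ge k$. Regular simplices of high dimension show that Theorem \ref{TH1} determines $C_k^{1/k}$ up to an absolute factor.

\begin{prop}\label{PRP4}
For $k\ge2$, we have
$$
\frac{e^{-k}}{3k}\le C_k\le\pi^{-k/2}.
$$
\end{prop}

\begin{proof}
Let $P$ be a regular simplex with $k^2$ vertices and edge length $\sqrt2$. Its $j$-faces have volume $\sqrt{j+1}/j!$, hence
$$
X_j:=j!\,\zeta_j(P)=\binom{k^2}{j+1}\sqrt{j+1}.
$$
Using $k!\ge\sqrt{2\pi k}\,k^ke^{-k}$, we find
$$
X_k\le\frac{k^{2k+2}\sqrt{k+1}}{(k+1)!}\le\frac{k^{k+1}e^k}{\sqrt{2\pi}} .
$$
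Moreover,
$$
\Big(\frac{X_k}{X_{k-1}}\Big)^k=k^k\Big(1-\frac1k\Big)^k\Big(1+\frac1k\Big)^{-k/2}\ge\frac{k^k}{4\sqrt e}.
$$
Therefore
$$
C_k\ge\frac{X_k^{k-1}}{X_{k-1}^k}\ge\frac{\sqrt{2\pi}}{4\sqrt e}\cdot\frac{e^{-k}}k\ge\frac{e^{-k}}{3k}.
$$
The upper bound is Theorem \ref{TH1}.
\end{proof}

\section{Final discussion}

The total mass of the flag measure $\tau_k(P,\cdot)$ of \cite{GHHRW} is proportional to the intrinsic volume $V_k(P)$, in which each $k$-face is weighted by its external angle. The Aleksandrov--Fenchel inequality implies that $(k!\,V_k)^{1/k}$ decreases with $k$ (see \cite{McM}). Theorem \ref{TH1} says that this monotonicity survives when the angles are omitted, although $\zeta_k$ is neither continuous nor monotone under inclusion.

Inequality \eqref{family} does not require the members of $\cG$ to be faces of one convex body. In particular, \eqref{th1} and \eqref{th1b} hold for every finite simplicial complex in $\R^d$, with $\zeta_k$ the total volume of its $k$-simplices. To see this, replace the vertices $x_1,\dots,x_N$ by the affinely independent points $(x_i,\ee e_i)\in\R^{d+N}$, apply \eqref{family} and let $\ee\to0$.

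In the language of incidence geometry, Lemma \ref{dual} turns every $k$-face into a joint of the lines belonging to its facets. The exponents in \eqref{th1} correspond to those in Zhang's theorem \cite{Zhang} on joints with multiplicities, which we have not used. In the argument of \cite{YZ}, the number of conditions at a joint is estimated by a product over $k$ independent lines. This is step (a) in the Appendix. Step (b) takes all the lines into account, and it is this step which produces the right order of the constant.

We have not determined $C_k$ exactly. For $k=2$, a disc and Theorem \ref{TH1} give $1/(2\pi)\le C_2\le1/\pi$. For large $k$, we do not know whether $C_k^{1/k}$ tends to the value $1/e$ suggested by the simplices of Section 6.

\section{Appendix}

It remains to prove the estimate needed for Proposition \ref{PRP1}. The spaces in question are inverse systems of ideals generated by powers of linear forms (see \cite{AP}). We use the standard formula for the dimension of a subspace of the Bargmann--Fock space as the integral of its reproducing kernel.

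\begin{lem}\label{local}
Let $u_1,\dots,u_N$ be unit vectors which span a $k$-dimensional Euclidean space $L$, let $\beta_1,\dots,\beta_N\ge0$, and put
$$
W:=\{z\in L:|\langle z,u_i\rangle|\le\beta_i\text{ for }i=1,\dots,N\}.
$$
Let $D(n)$ be the space of polynomials on $L$ which have degree at most $n\beta_i+1$ in direction $u_i$, for all $i$. Then
$$
\limsup_{n\to\infty}n^{-k}\dim D(n)\le\pi^{-k/2}\,V_k(W).
$$
\end{lem}

\begin{proof}
Let $\ee>0$ and $\gamma_i:=\beta_i+\ee$, and let $W_\ee$ be defined like $W$, with $\gamma_i$ in place of $\beta_i$. For $n>1/\ee$, the elements of $D(n)$ have degree less than $n\gamma_i$ in direction $u_i$.

We may assume that $\gamma_1\le\dots\le\gamma_N$. Let $i_1<\dots<i_k$ be the indices $i$ with $u_i\notin\lin\{u_1,\dots,u_{i-1}\}$, and put
$$
\Delta:=\gamma_{i_1}\cdots\gamma_{i_k},\qquad\theta:=\limsup_{n\to\infty}n^{-k}\dim D(n).
$$
We derive two bounds for $\theta$.

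\smallskip\noindent
(a) In coordinates with respect to the basis $u_{i_1},\dots,u_{i_k}$, an element of $D(n)$ has degree less than $n\gamma_{i_j}$ in the $j$th variable. Hence $\dim D(n)\le\prod_j\lceil n\gamma_{i_j}\rceil$, and
\begin{equation}\label{bounda}
\theta\le\Delta .
\end{equation}

\smallskip\noindent
(b) Let $e_1,\dots,e_k$ be the Gram--Schmidt orthonormalization of $u_{i_1},\dots,u_{i_k}$. Define a self-adjoint map $S$ by $Se_j:=\sqrt{\gamma_{i_j}}\,e_j$, so that $(\det S)^2=\Delta$. Since $u_i\in\lin\{e_j:i_j\le i\}$, the vectors $v_i:=Su_i$ satisfy
\begin{equation}\label{short}
\|v_i\|^2\le\gamma_i .
\end{equation}
The elements of $D':=\{f\circ S^{-1}:f\in D(n)\}$ have degree less than $n\gamma_i$ in direction $v_i$.

We regard them as holomorphic functions on the complexification $L_{\mathbb C}$ of $L$, to which $\langle\cdot,v\rangle$ is extended complex linearly, and we use the Hilbert norm
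$$
\|f\|_*^2:=\pi^{-k}\int_{L_{\mathbb C}}|f(z)|^2e^{-\|z\|^2}\,dz .
$$
In any orthonormal coordinates of $L$, the monomials $z^\omega/\sqrt{\omega!}$ are orthonormal for this norm. If $(f_m)$ is an orthonormal basis of $D'$, then
$$
B(z):=\sum_m|f_m(z)|^2=\max\{|f(z)|^2:f\in D',\ \|f\|_*=1\}
$$
and
\begin{equation}\label{trace}
\dim D(n)=\pi^{-k}\int_{L_{\mathbb C}}B(z)\,e^{-\|z\|^2}\,dz .
\end{equation}

Fix $i$, and choose orthonormal coordinates with $z_1=\langle z,v_i\rangle/\|v_i\|$. The elements of $D'$ contain only monomials $z^\omega$ with $\omega_1<n\gamma_i$. By the Cauchy--Schwarz inequality, we get for every $q\in(0,1]$
$$
B(z)\,e^{-\|z\|^2}\le e^{-|z_1|^2}\sum_{0\le j<n\gamma_i}\frac{|z_1|^{2j}}{j!}\le q^{-n\gamma_i}\,e^{-(1-q)|z_1|^2},
$$
where we used that $q^{j-n\gamma_i}\ge1$ for $j<n\gamma_i$.

Now substitute $z=\sqrt n\,S^{-1}w$. The real Jacobian of this substitution is $n^k/\Delta$, and \eqref{short} gives $|z_1|^2\ge n|\langle w,u_i\rangle|^2/\gamma_i$. With
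$$
\chi(w):=\min_{1\le i\le N}\ \inf_{0<q\le1}\ q^{-\gamma_i}\exp\Big(-(1-q)\frac{|\langle w,u_i\rangle|^2}{\gamma_i}\Big),
$$
we thus obtain from \eqref{trace}
$$
n^{-k}\dim D(n)\le\frac1{\pi^k\Delta}\int_{L_{\mathbb C}}\chi(w)^n\,dw .
$$
The choice $q=1$ shows that $\chi\le1$. The choice $q=1/2$ shows that $\chi$ is integrable, because the $u_i$ span $L$. If $|\langle w,u_i\rangle|>\gamma_i$ for some $i$, then a value of $q$ slightly below $1$ gives $\chi(w)<1$. Hence $\chi(w)=1$ is only possible if both the real and the imaginary part of $w$ lie in $W_\ee$. By dominated convergence,
\begin{equation}\label{boundb}
\theta\le\frac{V_k(W_\ee)^2}{\pi^k\Delta}.
\end{equation}

Multiplying \eqref{bounda} and \eqref{boundb}, we arrive at $\theta\le\pi^{-k/2}V_k(W_\ee)$. The compact sets $W_\ee$ decrease to $W$ as $\ee\to0$, and the assertion follows.
\end{proof}

\end{document}
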